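\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem*{corE}{Corollary E}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FV}{\mathrm{FV}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fh}{\mathfrak{h}}

\begin{document}

\title[Filling functions and $\Sigma$-invariants of subdirect products]{Polynomial isoperimetric inequalities and the Bieri-Neumann-Strebel-Renz invariants of subdirect products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a direct product of groups of type $F_n$, where $n\geq 2$, and let $P$ be a subgroup whose projection to any $n$ factors has finite index. We show that the Dehn function of $P$ and its filling functions up to dimension $n$ are bounded by a power of those of $G$. It follows that every finitely presented residually free group satisfies a polynomial isoperimetric inequality, as asked by Dison and conjectured by Bridson, and that the same holds in all higher dimensions allowed by the finiteness properties of the group. For finitely presented subgroups of a product of three limit groups we obtain a quartic bound. The same construction proves the Monoidal Virtual Surjection Conjecture of Kochloukova and Lima on the $\Sigma$-invariants of subdirect products of limit groups.
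\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the filling functions and the $\Sigma$-invariants of subgroups of a direct product $G=G_1\times\dots\times G_m$. For $J\subseteq\{1,\dots,m\}$ let $p_J$ be the projection onto $G_J=\prod_{i\in J}G_i$. A subgroup $P$ of $G$ \emph{virtually surjects on $n$-tuples} if $p_J(P)$ has finite index in $G_J$ whenever $|J|=n$.

Such subgroups arise in several ways. Sidki's weak commutativity group $\mathfrak X(\Gamma)$ maps with abelian kernel onto a subgroup of $\Gamma\times\Gamma\times\Gamma$ that surjects on pairs, and Kochloukova's study of $\Sigma^1$ and $\Sigma^2$ of $\mathfrak X(\Gamma)$ in \cite{K2} is built around this quotient. They also account for all finitely presented residually free groups. By work of Bridson, Howie, Miller and Short \cite{BHMS} and of Kochloukova \cite{K1}, a residually free group of type $FP_n$ with $n\geq2$ embeds in a product of limit groups so that it has finite index or virtually surjects on $n$-tuples.

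The qualitative theory is now understood. If the factors are of type $F_n$, $n\geq 2$, then a subgroup that virtually surjects on $n$-tuples is of type $F_n$. This was proved for $n=2$ in \cite{BHMS}, conjectured in general by Kuckuck \cite{Ku1}, and recently proved by Cohen and Shusterman \cite{CS}. Kuckuck gave a second proof in \cite{Ku2}.

Much less has been known about the geometry of these groups. Dison \cite{D} asked whether finitely presented subgroups of products of free groups satisfy polynomial isoperimetric inequalities, and Bridson conjectured that all finitely presented residually free groups do; see \cite{A1}. Dison settled the case of subgroups of type $FP_{m-1}$ in a product of $m\geq3$ limit groups. When the factors are free, Ascari, Bertolotti, Italiano, Llosa Isenrich and Migliorini \cite{A1} obtained the uniform bound $\ell^9$ in that case. These subgroups are virtually kernels of maps to abelian groups, which a general finitely presented residually free group is not \cite{BHMS}.

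Our main result applies to arbitrary factors and in every dimension. We write $\delta$ for the Dehn function and $\FV^k$ for the function that measures fillings of $(k-1)$-cycles by $k$-chains. By convention these functions are at least linear.

\begin{theoremA}
Let $2\leq n\leq m$, let $G_1,\dots,G_m$ be groups of type $F_n$, and let $P$ be a subgroup of $G=G_1\times\dots\times G_m$ that virtually surjects on $n$-tuples. Then $P$ is of type $F_n$ and there is a number $d$ such that
$$\delta_P\preccurlyeq(\delta_G)^d\quad\text{and}\quad \FV^k_P\preccurlyeq(\FV^k_G)^d\ \text{ for }2\leq k\leq n.$$
\end{theoremA}

The first assertion is the theorem of Cohen and Shusterman, which our proof recovers along the way. The inequalities answer the question of Dison and Bridson, together with its higher dimensional analogue.

\begin{corB}
Every finitely presented residually free group has a polynomially bounded Dehn function. If it is of type $FP_n$, then $\FV^2,\dots,\FV^n$ are polynomially bounded too.
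\end{corB}

The exponent has to depend on the group, since Llosa Isenrich and Tessera \cite{LT} found finitely presented residually free groups with Dehn function at least $\ell^r$ for every $r$. For three factors our method gives an explicit bound.

\begin{theoremC}
Let $G_1,G_2,G_3$ be $\mathrm{CAT}(0)$ groups and let $P\leq G_1\times G_2\times G_3$ virtually surject on pairs. Then $\delta_P(\ell)\preccurlyeq\ell^4$. The same bound holds for every finitely presented subgroup of a product of three limit groups.
\end{theoremC}

By grouping factors, Theorem C covers the subgroups of products of $m\geq 3$ limit groups that virtually surject on $(m-1)$-tuples, and so it lowers the exponent $9$ of \cite{A1} to $4$. This is optimal, because the Bridson-Dison subgroup of a product of three free groups has quartic Dehn function \cite{A2}.

The construction behind Theorem A works for certain subsets of $G$ that are not subgroups. This gives information on the $\Sigma$-invariants.

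\begin{theoremD}
Let $P$ be as in Theorem A and let $1\leq k\leq n$. If a character $\chi:P\to\R$ is non-zero on $P\cap\ker p_J$ for every $J$ with $|J|=k$, then $[\chi]\in\Sigma^k(P)$.
\end{theoremD}

For characters with cyclic image Theorem D can be deduced from \cite{CS}, so its new content concerns the remaining characters. It gives the missing direction of the Monoidal Virtual Surjection Conjecture of Kochloukova and Lima \cite{KL}. Recall that $P$ is a \emph{full subdirect product} if it maps onto every factor and meets every factor non-trivially.

\begin{corE}
Let $P$ be a finitely presented full subdirect product of $m\geq2$ non-abelian limit groups. Suppose that $P$ is of type $FP_n$, where $1\leq n\leq m$. Then
$$\Sigma^n(P)=\Sigma^n(P,\Z)=\Sigma^n(P,\Q)=\{[\chi]\mid \chi(P\cap\ker p_J)\neq0\text{ whenever }|J|=n\}.$$
In particular the complement of $\Sigma^n(P)$ is a finite union of rationally defined subspheres.
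\end{corE}

As in \cite{GS}, \cite{D} and \cite{ABDDY}, we fill a cycle in the ambient group and then push the filling into the subgroup. Pushing one unit at a time would give an exponential bound. In Section \ref{sec-rho} we construct a function $\rho$ that measures the distance from $P$ and that can be decreased by a definite \emph{proportion} even when $n$ of the factors are out of our control. In Section \ref{sec-retract} we adjust a map of an $n$-dimensional complex so that near each point all but $n$ of its coordinates are constant, and hence free to move. The coverings used for this come from Kolmogorov's superposition theorem \cite{Ko}, \cite{O}. One step multiplies the maximum of $\rho$ by a constant less than $1$ and the Lipschitz constant by a bounded factor. Only logarithmically many steps are needed, so the total cost is polynomial. This way of obtaining polynomial bounds goes back to Gromov \cite[5.F]{Gr}.

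\section{Preliminaries on filling functions and the $\Sigma$-invariants}

By a \emph{$P$-complex} we mean a simplicial complex with a free simplicial action of $P$ that has finitely many orbits of simplices. Let $P$ be of type $F_n$, $n\geq2$, and let $Z$ be an $(n-1)$-connected $P$-complex. The Dehn function $\delta_P(\ell)$ is the maximal area of an edge loop of length at most $\ell$ in $Z$. For $2\leq k\leq n$, the number $\FV^k_P(\ell)$ is the least $T$ such that every integral $(k-1)$-cycle of $\ell^1$-norm at most $\ell$ bounds a $k$-chain of norm at most $T$. We replace each of these functions by its maximum with $\ell$.

We write $f\preccurlyeq g$ if $f(\ell)\leq Cg(C\ell)+C\ell$ for some $C$. Up to the resulting equivalence, the functions above do not depend on $Z$ and are unchanged on passing to a subgroup of finite index. For $k\geq 2$ the $k$-th order homotopical Dehn function is bounded by $\FV^{k+1}$, see \cite{Y}, so Corollary B applies to it as well.

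Coning along geodesics shows that a $\mathrm{CAT}(0)$ group is of type $F_\infty$ and has $\FV^k(\ell)\preccurlyeq\ell^2$ for all $k$. It also shows that a loop of length $\ell$ has a filling of area $O(\ell^2)$ within distance $O(\ell)$ of the loop. See \cite[Chapters 3 and 10]{E}.

An increasing family of spaces $(X_R)$ is \emph{essentially $(k-1)$-connected} if for every $R_0$ there is $R\geq R_0$ such that every map $S^j\to X_{R_0}$ with $0\leq j<k$ is null-homotopic in $X_R$. Brown's criterion \cite{Br} states that $P$ is of type $F_n$ if it acts freely on an $(n-1)$-connected complex that is exhausted by an essentially $(n-1)$-connected family of invariant cocompact subcomplexes.

A \emph{character} is a non-zero homomorphism $\chi:P\to\R$, and $[\chi]$ is its class modulo positive multiples. Choose a continuous function on $Z$, also denoted by $\chi$, with $\chi(gz)=\chi(g)+\chi(z)$. For $k\leq n$ we have $[\chi]\in\Sigma^k(P)$ if and only if there is $a\geq0$ such that every map $S^j\to\chi^{-1}[0,\infty)$ with $j<k$ is null-homotopic in $\chi^{-1}[-a,\infty)$. This condition is unchanged on restricting $\chi$ to a subgroup of finite index. The homological invariants satisfy
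$$\Sigma^k(P)\subseteq\Sigma^k(P,\Z)\subseteq\Sigma^k(P,\Q).$$
For these facts see \cite{BR}, \cite{Re}. We need the following standard observation.

\begin{lemma}\label{slab}
If the slabs $Z_a=\chi^{-1}[-a,a]$ form an essentially $(k-1)$-connected family, then $[\chi]\in\Sigma^k(P)$.
\end{lemma}

\begin{proof}
Choose $1=a_0\leq a_1\leq\dots\leq a_k$ such that $j$-spheres in $Z_{a_j}$ are null-homotopic in $Z_{a_{j+1}}$. Extend a given map $S^j\to\chi^{-1}[0,\infty)$, $j<k$, to a map $f$ from the disc to $Z$. Triangulate the disc so that $\chi f$ varies by less than $1$ on each simplex. Let $A$ be the union of the closed simplices on which $\chi f$ takes a value $\leq-1$, and $B$ the union of the others. Then $A$ misses the boundary sphere and $f(A\cap B)\subseteq Z_1$. Extend $f|_{A\cap B}$, one skeleton at a time, to a map $A\to Z_{a_k}$. Together with $f|_B$ this is a filling in $\chi^{-1}[-a_k,\infty)$.
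\end{proof}

\section{Preliminaries on subdirect products and limit groups}

Limit groups are the finitely generated fully residually free groups. They are $\mathrm{CAT}(0)$ groups \cite{AB}, and every finitely generated residually free group embeds in a direct product of finitely many of them \cite{BMR}. The next lemma is taken from \cite{BHMS}.

\begin{lemma}\label{neat}
A finitely generated subgroup $P$ of a product of $m$ limit groups embeds with finite index in $\Z^a\times\overline P$ for some $a\geq 0$, where $\overline P$ is a full subdirect product of at most $m$ non-abelian limit groups.
\end{lemma}

\begin{proof}
Replace the factors by the projections of $P$, and discard one at a time the factors that meet $P$ trivially. Let $A$ be the product of the abelian factors, and $\overline P$ the projection of $P$ to the product of the others. Write $A=A_0\times A_1$, where $A_0$ contains $P\cap A$ with finite index. Then $P$ embeds with finite index in $A_0\times\overline P$.
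\end{proof}

\begin{theorem}[\cite{BHMS}, \cite{K1}]\label{necessary}
Let $P$ be a full subdirect product of $m$ non-abelian limit groups. If $P$ is of type $FP_n$, where $2\leq n\leq m$, then $P$ virtually surjects on $n$-tuples.
\end{theorem}

\begin{theorem}[\cite{KL}]\label{KLthm}
Let $P$ and $n$ be as in Corollary E and put $P_\chi=\{g\in P\mid\chi(g)\geq0\}$. If $[\chi]\in\Sigma^n(P,\Q)$, then $p_J(P_\chi)=p_J(P)$ whenever $|J|=n$.
\end{theorem}

The equality $p_J(P_\chi)=p_J(P)$ holds exactly when $\chi(P\cap\ker p_J)\neq0$.

We return to arbitrary finitely generated factors. Write $\gamma_j$ for the terms of the lower central series. The commutator argument below is also from \cite{BHMS}.

\begin{lemma}\label{nilpotent}
If $P$ virtually surjects on pairs, then there are subgroups $G_i^0$ of finite index in $G_i$ such that $\gamma_{m-1}(G_i^0)\subseteq P$ and $\gamma_m(G_i^0)\subseteq[P,P]$.
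\end{lemma}

\begin{proof}
Put $G_i^0=\bigcap_{j\neq i}p_i(P\cap\ker p_j)$. Given $x_j\in G_i^0$ for $j\neq i$, choose $g_j\in P$ with $p_i(g_j)=x_j$ and $p_j(g_j)=1$. The iterated commutator of the $g_j$ equals that of the $x_j$, which proves the first inclusion. If $u\in\gamma_{m-1}(G_i^0)$ and $x\in G_i^0$, then $[u,x]=[u,g]$ for any $g\in P$ with $p_i(g)=x$. This proves the second.
\end{proof}

In Theorems A, C and D we may replace $G_i$ by $G_i^0$ and $P$ by $P\cap\prod G_i^0$. We can therefore assume that
\begin{equation}\label{reduction}
\gamma_{m-1}(G)\subseteq P,\qquad\text{and in Theorem D also }\chi(\gamma_m(G))=0.
\end{equation}

We use the theory of lattices in nilpotent Lie groups \cite[Chapter II]{Ra}. Let $N_i$ be the real Mal'cev completion of $G_i/\gamma_m(G_i)$ modulo torsion. Put $N=\prod N_i$ and let $h=\prod h_i:G\to N$ be the natural map. Its image is a lattice and its kernel contains $\gamma_m(G)$ with finite index.

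There is a unique closed connected subgroup $H(P)$ of $N$ in which $h(P)$ is a cocompact lattice. A character $\chi$ as in (\ref{reduction}) factors through $h(P)$ and extends to a continuous homomorphism $H(P)\to\R$. We denote the kernel of this extension by $H(\chi)$. It is connected.

\begin{lemma}\label{hull}
Assume (\ref{reduction}) and let $A$ be a subset of $G$.

a) We have $h(A)\subseteq H(P)B$ for some compact set $B$ if and only if $A\subseteq PF$ for some finite set $F$.

b) We have $h(A)\subseteq H(\chi)B$ for some compact set $B$ if and only if $A\subseteq\{g\in P\mid|\chi(g)|\leq a\}F$ for some $a$ and some finite set $F$.

c) If $p_J(P)$ has finite index in $G_J$, then $p_J(H(P))=N_J$. If moreover $\chi(P\cap\ker p_J)\neq0$, then $p_J(H(\chi))=N_J$.
\end{lemma}

\begin{proof}
a) We have $H(P)B\subseteq h(P)B'$ with $B'$ compact. The set $h^{-1}(B')$ is a finite union of cosets of $\gamma_m(G)\subseteq P$. The converse is clear.

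b) Suppose $h(A)\subseteq H(\chi)B$. By a) each element of $A$ has the form $gf$ with $g\in P$ and $f$ in a finite set. Then $h(g)\in H(\chi)\,(Bh(f)^{-1}\cap H(P))$, so $\chi(g)$ is bounded. The converse holds because $H(P)/H(\chi)\simeq\R$.

c) The connected subgroup $p_J(H(P))$ contains a lattice of $N_J$, so it equals $N_J$. Suppose $g\in P\cap\ker p_J$ and $\chi(g)\neq0$. The one-parameter subgroup through $h(g)$ lies in $\ker p_J$ and is a complement to $H(\chi)$ in $H(P)$.
\end{proof}

\section{A height function on the direct product}\label{sec-rho}

In this section and the next we fix integers $1\leq n\leq m$ and the following data:

1. finitely generated groups $G_i$ and homomorphisms $h_i$ from $G_i$ onto lattices in simply connected nilpotent Lie groups $N_i$;

2. a closed connected subgroup $H$ of $N=\prod N_i$ with $p_J(H)=N_J$ whenever $|J|=n$;

3. connected $G_i$-complexes $Y_i$ with their standard path metrics.

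The subgroup $H$ need not be rational. We give $Y=\prod Y_i$ the maximum of the metrics of the factors and fix a vertex $o=(o_i)$. We write $y_i$ for the $i$-th coordinate of $y$.

\begin{prop}\label{descent}
There are a Lipschitz function $\rho:Y\to[0,\infty)$ and positive constants $c\leq1/8$, $\eta$, $C$, $r_0$ with the following properties.

a) For $A\subseteq G$, the function $\rho$ is bounded on $Ao$ if and only if $h(A)\subseteq HB$ for some compact set $B$.

b) Let $r\geq r_0$ and $T_r=\rho^{-1}[r/2,r]$. One can choose for each $y\in T_r$ and each $i$ a $Cr$-Lipschitz path $\gamma_{i,y}:[0,1]\to Y_i$ starting at $y_i$, so that the following holds. Let $y,y^1,\dots,y^m\in T_r$ with $d(y,y^i)\leq\eta r$, let $t_1,\dots,t_m\in[0,1]$, and put $y'=(\gamma_{i,y^i}(t_i))_i$. Then
$$\rho(y')\leq\rho(y)+cr.$$
If moreover $t_i=1$ for all but at most $n$ indices $i$, then
$$\rho(y')\leq\rho(y)-cr.$$
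\end{prop}

\begin{proof}
If $H=N$ we take $\rho=0$, so assume $H\neq N$.

\medskip\noindent\emph{Step 1. Passing to a graded group.}
Let $F_i$ be the free group on a finite generating set of $G_i$, and let $F=\prod F_i$ act on $Y$ through $G$. Choose $\nu$ at least the nilpotency class of $N$. Let $\widetilde N_i$ be the free nilpotent Lie group of class $\nu$ on the same generators as $F_i$, with Lie algebra $\fn_i$. The image of $F_i$ is a lattice in $\widetilde N_i$, and $h_i$ induces an epimorphism $\widetilde N_i\to N_i$. We use the same letter for an element of $F$ and for its image in $\widetilde N=\prod\widetilde N_i$.

Let $\widetilde H$ be the preimage of $H$ in $\widetilde N$. It is connected and maps onto each product of $n$ factors. Let $\fh$ be its Lie algebra.

The Lie algebra $\fn=\bigoplus\fn_i$ is graded, and is generated by its part of degree one. Let $\Delta_s$, for $s>0$, be the automorphism that multiplies degree $j$ by $s^j$, and also the corresponding automorphism of $\widetilde N$. Fix an inner product on $\fn$ for which the $\fn_i$ are orthogonal. Fix also a Carnot-Carath\'eodory metric $d_C$ on $\widetilde N$. It is left invariant, proper and geodesic, and $\Delta_s$ multiplies it by $s$. By the \v Svarc-Milnor lemma its restriction to the image of $F_i$ is quasi-isometric to the word metric of that image.

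Choose a basis $b_1,\dots,b_l$ of $\fh$ whose homogeneous components of lowest degree are linearly independent, and let $w_j$ be the lowest degree occurring in $b_j$. The vectors $b_j(s)=s^{-w_j}\Delta_sb_j$ are polynomial in $s$. For $s\in[0,1]$ let $\fh_s$ be their span. Then $\fh_s=\Delta_s\fh$ for $s>0$, and $\fh_0$ is a graded subalgebra. Put $H_s=\exp\fh_s$. We claim that
\begin{equation}\label{transverse}
\fh_s+\sum_{i\notin J}\fn_i=\fn\qquad\text{for }s\in[0,1]\text{ and }|J|\leq n.
\end{equation}
For $s>0$ this is the hypothesis on $H$. The subalgebra $\fh_0$ contains the degree one component of every element of $\fh$. Its projection to $\bigoplus_{i\in J}\fn_i$ therefore contains everything of degree one, and so is surjective. This proves (\ref{transverse}).

\medskip\noindent\emph{Step 2. The function $\rho$.}
Let $E$ be a graded complement to $\fh_0$ in $\fn$. For $a\in\R^l$ and $e\in E$ consider
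$$\log\Big(\exp\big(\textstyle\sum_j a_jb_j(s)\big)\exp(e)\Big).$$
Its component of degree $k$ is $\sum_{w_j=k}a_jb_j(0)+e_k$ plus a polynomial in $s$ and in the variables of smaller degree. Solving degree by degree, we see that for each $x\in\widetilde N$ there is a unique $\pi_s(x)\in E$ with $x\in H_s\exp\pi_s(x)$, and that $\pi_s(x)$ is polynomial in $(s,\log x)$. Put
$$|e|=\Big(\sum_k\|e_k\|^{2\nu!/k}\Big)^{1/(2\nu!)},\qquad\varphi_s(x)=|\pi_s(x)|.$$
The function $\varphi_s$ is invariant under left multiplication by $H_s$. It is smooth in $(s,x)$ wherever it is non-zero. Since $|\Delta_se|=s|e|$, we have
\begin{equation}\label{scaling}
\varphi_1(x)=r\,\varphi_{1/r}(\Delta_{1/r}x)\qquad\text{for }r\geq1.
\end{equation}

Call a pair $(s,x)$ \emph{admissible} if $1/4\leq\varphi_s(x)\leq2$. Up to left multiplication of $x$ by $H_s$, the admissible pairs form a compact set. All the uniform estimates below come from this compactness.

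For $w\in F$ put $\rho(wo)=\varphi_1(w)$. This is well defined, because $\widetilde H$ contains the kernel of $\widetilde N\to N$. Suppose $r=\varphi_1(w)$ is large, and put $s=1/r$. If $u$ is a generator or its inverse, then $\Delta_su=\exp(s\log u)$, so by (\ref{scaling})
$$\varphi_1(wu)=r\,\varphi_s\big(\Delta_s(w)\exp(s\log u)\big)=r(1+O(s))=r+O(1).$$
If $\varphi_1(w)$ is bounded, then so is $\varphi_1(wu)$. Hence $\rho$ is Lipschitz on the orbit $Go$, and we extend it to a non-negative Lipschitz function on $Y$. Part a) holds because $\varphi_1$ is continuous and its sublevel sets are compact modulo $\widetilde H$.

\medskip\noindent\emph{Step 3. The gradient.}
For admissible $(s,x)$, let $v(s,x)=(v_1,\dots,v_m)\in\bigoplus\fn_i$ be the gradient at $0$ of the function $\xi\mapsto\varphi_s(x\exp\xi)$. It depends only on $s$ and the coset $H_sx$. It is non-zero, since $\varphi_s(\exp\Delta_te)=t|e|$ for $e\in E$. It is orthogonal to $\mathrm{Ad}(x^{-1})\fh_s$, by left invariance.

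The $\fn_i$ are ideals, so (\ref{transverse}) remains true with $\mathrm{Ad}(x^{-1})\fh_s$ in place of $\fh_s$. Thus the $v_i$ with $i\notin J$ cannot all vanish if $|J|\leq n$. By compactness there are $\mu,\varepsilon_0,C_0>0$ such that, for all admissible pairs, $\|v\|\leq C_0$,
$$\sum_{i\notin J}\|v_i\|^2\geq\mu\qquad\text{for }|J|\leq n,$$
and
$$\varphi_s(x\exp\xi)\leq\varphi_s(x)+\langle v,\xi\rangle+C_0\|\xi\|^2\qquad\text{for }\|\xi\|\leq\varepsilon_0.$$
Choose $\varepsilon>0$ with $\varepsilon C_0\leq\varepsilon_0$, $\varepsilon C_0^3\leq\mu/4$ and $\varepsilon\mu\leq1/4$, and put $c=\varepsilon\mu/2$. For $t_i\in[0,1]$ and $\xi=(-\varepsilon t_iv_i)_i$ we obtain
\begin{equation}\label{smooth}
\varphi_s(x\exp\xi)-\varphi_s(x)\leq
\begin{cases}
c/2&\text{always,}\\
-3c/2&\text{if $t_i=1$ for all but at most $n$ indices.}
\end{cases}
\end{equation}

\medskip\noindent\emph{Step 4. The paths.}
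Let $\alpha,\eta>0$ be small, let $r$ be large and put $s=1/r$. The constants implied by $O(\cdot)$ below do not depend on $\alpha$, $\eta$ or $r$. For each $y\in T_r$ choose $w_y\in F$ with $d(y,w_yo)=O(1)$, and put $x_y=\Delta_sw_y$. Then $\varphi_s(x_y)=\rho(y)/r+O(s)$, so $(s,x_y)$ is admissible. Write $v(y)=v(s,x_y)$.

Choose an integer $M=M(\alpha)$ such that $d_C(1,\exp\xi)\leq\alpha$ whenever $\|\xi\|\leq\varepsilon_0/M$. For $0\leq j\leq M$ pick $\lambda_j$ in the image of $F_i$ at distance $O(1)$ from $\Delta_r\exp(-\varepsilon jv_i(y)/M)$, with $\lambda_0=1$. Each $\lambda_j^{-1}\lambda_{j+1}$ is represented by a word of length $O(\alpha r+1)$.

The path $\gamma_{i,y}$ goes from $y_i$ to $(w_y)_io_i$ and then follows these $M$ words in turn, taking time $1/M$ for each. (The short initial segment is counted with the first word.) It is $Cr$-Lipschitz for a constant $C=C(\alpha)$. For each $t$ there is $u\in F_i$, a prefix of the concatenated word, such that
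\begin{equation}\label{track}
d\big(\gamma_{i,y}(t),(w_y)_iu\,o_i\big)=O(1),\qquad d_C\big(\Delta_su,\exp(-\varepsilon tv_i(y))\big)=O(\alpha+s).
\end{equation}

Now let $y,y^i,t_i,y'$ be as in b). There are $z^i\in F$ of length $O(\eta r+1)$ such that $w_{y^i}$ and $w_yz^i$ have the same image in $G$. Then $d_C(1,\Delta_sz^i)=O(\eta+s)$, and $v(y^i)=v(s,x_y\Delta_sz^i)$. So $v(y^i)$ is uniformly close to $v(y)$ when $\eta$ and $s$ are small.

Let $u_i$ be given by (\ref{track}) for the point $\gamma_{i,y^i}(t_i)$, and put $b=((z^i)_iu_i)_i\in F$. Then $d(y',w_ybo)=O(1)$, and (\ref{scaling}) gives
$$\rho(y')/r=\varphi_s(x_y\Delta_sb)+O(s).$$
As $\alpha,\eta,s$ tend to $0$, the distance from $\Delta_sb$ to $\exp\xi$, where $\xi=(-\varepsilon t_iv_i(y))_i$, tends to $0$ uniformly. We can therefore fix $\alpha$, $\eta$ and $r_0$ so that for $r\geq r_0$ the number $(\rho(y')-\rho(y))/r$ differs from $\varphi_s(x_y\exp\xi)-\varphi_s(x_y)$ by at most $c/2$. Part b) now follows from (\ref{smooth}).
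\end{proof}

Let $\Lambda$ be a Lipschitz constant for $\rho$. Decreasing $\eta$, we assume from now on that $\eta\leq1$ and $\Lambda\eta\leq c$.

\section{Pushing complexes at polynomial cost}\label{sec-retract}

A \emph{cubical $n$-complex} will mean a union $K$ of faces of dimension at most $n$ of a cube $[0,1]^V$, where $V$ is a finite set. We use the supremum norm, and we call a map on $K$ $L$-Lipschitz if it is so on each face. No constant in this section depends on $V$ or $K$.

The next lemma is a version of the covering used by Kolmogorov \cite{Ko}.

\begin{lemma}\label{cover}
There is a constant $C_1=C_1(m)$ with the following property. For each cubical $n$-complex $K$ and each integer $q\geq1$ there are maps $\kappa_i:K\to K$ and $\beta_i:K\to[0,1]$, for $1\leq i\leq m$, such that

a) $\kappa_i$ preserves each face, is $C_1$-Lipschitz, and moves each point by at most $1/q$;

b) $\beta_i$ is $C_1q$-Lipschitz, and $\kappa_i$ is locally constant on the set where $\beta_i>0$;

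c) at each point of $K$ we have $\beta_i=1$ for all but at most $n$ indices $i$.
\end{lemma}

\begin{proof}
Fix disjoint closed intervals $I_1,\dots,I_m$ in $(0,1)$, and a non-degenerate closed interval $I_i'$ in the interior of each $I_i$. Choose piecewise linear functions $k_i,b_i:[0,1]\to[0,1]$ as follows. The function $k_i$ is $0$ to the left of $I_i'$ and $1$ to the right of it. The function $b_i$ is $0$ on $I_i'$ and $1$ outside $I_i$. Extend them to $\R$ by $k_i(t+1)=k_i(t)+1$ and $b_i(t+1)=b_i(t)$, and put
$$\kappa_i(x)=\big(k_i(qx_v)/q\big)_{v\in V},\qquad\beta_i(x)=\min_{v\in V}b_i(qx_v).$$
Parts a) and b) are immediate. A point of $K$ has at most $n$ coordinates different from $0$ and $1$, and for each of them $b_i(qx_v)<1$ for at most one $i$. This gives c).
\end{proof}

\begin{lemma}\label{step}
There is a constant $A\geq1$ with the following property. Let $L\geq r\geq r_0$, let $K$ be a cubical $n$-complex, and let $f:K\to Y$ be $L$-Lipschitz with $\rho f\leq r$. Then there is an $AL$-Lipschitz map $f':K\to Y$ such that $\rho f'\leq(1-c)r$, and $f'(x)=f(x)$ whenever $\rho f(x)\leq r/2$.
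\end{lemma}

\begin{proof}
Apply Lemma \ref{cover} with $q=\lceil L/(\eta r)\rceil$. Note that $L/(\eta r)\leq q\leq2L/(\eta r)$. Define $\theta,\theta':K\to[0,1]$ by truncating to $[0,1]$ the functions
$$\frac{\rho f-r/2}{r/8}\quad\text{and}\quad\frac{\rho f-5r/8}{r/8}$$
respectively. Thus $\theta=1$ wherever $\theta'>0$. Put $\tau_i=\theta'\beta_i$ and define $f'=(f_i')_i$ by
\begin{equation}\label{formula}
f_i'(x)=
\begin{cases}
f_i\big((1-\theta(x))x+\theta(x)\kappa_i(x)\big)&\text{if }\tau_i(x)=0,\\[2pt]
\gamma_{i,f(\kappa_i(x))}(\tau_i(x))&\text{if }\tau_i(x)>0.
\end{cases}
\end{equation}
We have $d(f(x),f(\kappa_i(x)))\leq L/q\leq\eta r$. So if $\rho f(x)\geq5r/8$, then $f(\kappa_i(x))\in T_r$ and the path in the second line is defined. At such points the second line gives the correct value also when $\tau_i(x)=0$, because the path starts at $f_i(\kappa_i(x))$. Clearly $f'(x)=f(x)$ if $\rho f(x)\leq r/2$.

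We estimate the Lipschitz constant. The functions $\theta$ and $\theta'$ are $(8\Lambda L/r)$-Lipschitz. Hence the map $x\mapsto(1-\theta(x))x+\theta(x)\kappa_i(x)$ has Lipschitz constant at most
$$1+C_1+\frac{8\Lambda L}{rq}\leq 1+C_1+8\Lambda\eta.$$
So the first line of (\ref{formula}) defines an $O(L)$-Lipschitz map on all of $K$. The function $\tau_i$ is $O(L/r)$-Lipschitz. On an open segment where $\tau_i>0$ the map $\kappa_i$ is constant, so there $f_i'$ is the composite of $\tau_i$ with a single $Cr$-Lipschitz path. This description extends to the endpoints of the segment, where it agrees with the first line if $\tau_i$ vanishes. Cutting an arbitrary segment in a face at the first and last zeros of $\tau_i$, we conclude that $f'$ is $O(L)$-Lipschitz.

It remains to bound $\rho f'(x)$. If $\theta'(x)=0$, then $d(f(x),f'(x))\leq\eta r$, so
$$\rho f'(x)\leq5r/8+cr\leq(1-c)r.$$
If $\theta'(x)>0$, we apply Proposition \ref{descent} b) with $y=f(x)$, $y^i=f(\kappa_i(x))$ and $t_i=\tau_i(x)$. When $\rho f(x)\leq3r/4$ it gives $\rho f'(x)\leq3r/4+cr\leq(1-c)r$. When $\rho f(x)\geq3r/4$ we have $\theta'(x)=1$, so by Lemma \ref{cover} c) all but at most $n$ of the $t_i$ are equal to $1$. Then $\rho f'(x)\leq r-cr$.
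\end{proof}

Triangulate $Y$ by barycentric subdivision of its product cell structure, so that it becomes a $G$-complex. Let $Y_R$ be the largest subcomplex on which $\rho\leq R$.

\begin{theorem}\label{retract}
There is a number $d$ such that for each $R_0$ there are $R\geq R_0$ and $C_2$ with the following property. Let $t\geq1$ and let $K$ be a finite subcomplex of $Y_t$ of dimension at most $n$. Then there are a subdivision $K'$ of $K$, in which each simplex is cut into at most $C_2t^d$ simplices, and a simplicial map $g:K'\to Y_R$ such that $g(\sigma)\subseteq\sigma$ for each simplex $\sigma$ of $K\cap Y_{R_0}$.
\end{theorem}

\begin{proof}
Let $V$ be the vertex set of $K$. Dividing the barycentric coordinates of a point by the largest of them identifies $K$ with a cubical $n$-complex in $[0,1]^V$. Each simplex becomes the union of a bounded number of faces. The inclusion $f:K\to Y$ is then $C_3$-Lipschitz, where $C_3\geq1$ does not depend on $K$.

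Put $R_1=\max(r_0,2R_0,1)$. Apply Lemma \ref{step} repeatedly, with $r=(1-c)^jt$ and $L=A^jC_3t$ for $j=0,1,2,\dots$, for as long as $r\geq R_1$. There are at most $1+\log t/|\log(1-c)|$ steps, and none of them changes the map on $K\cap Y_{R_0}$. We obtain a map $\overline f:K\to Y$ that is the inclusion on $K\cap Y_{R_0}$ and satisfies $\rho\overline f\leq R_1$. Its Lipschitz constant is $O(t^e)$, where
$$e=1+\frac{\log A}{|\log(1-c)|}.$$

By cocompactness, the cover of $Y$ by the open stars of its vertices has a positive Lebesgue number. Cut each face of $K$ into cubes whose side is a sufficiently small multiple of $t^{-e}$, and subdivide these barycentrically. On the resulting complex $K'$ the map $\overline f$ has a simplicial approximation $g$. The point $g(x)$ lies in the smallest closed simplex containing $\overline f(x)$, so $g$ has the required properties with $d=ne$ and $R=R_1+O(1)$.
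\end{proof}

\begin{cor}\label{push}
Let $R_0,R,C_2,d,t$ be as in Theorem \ref{retract}.

a) If $Y$ is $(n-1)$-connected, then the family $(Y_R)$ is essentially $(n-1)$-connected.

b) Let $k\leq n$. If a cycle in $Y_{R_0}$ bounds a $k$-chain of norm $T$ in $Y_t$, then it bounds a $k$-chain of norm at most $C_2t^dT$ in $Y_R$.

c) Let $n\geq2$. If an edge loop in $Y_{R_0}$ has area $T$ in $Y_t$, then it has area at most $C_2t^dT$ in $Y_R$.
\end{cor}

\begin{proof}
In each case apply Theorem \ref{retract} to a finite complex $K$ that carries the filling. In a) we first homotope the sphere into the $(n-1)$-skeleton of $Y_{R_0}$ and fill it in the $n$-skeleton of $Y$.

The restriction of $g$ to $K\cap Y_{R_0}$ is homotopic to the inclusion by a straight line homotopy, which gives a). Subdivision followed by $g$ is a chain map of norm at most $C_2t^d$. On $K\cap Y_{R_0}$ it preserves each simplex, so there it is the identity. This gives b). Finally, $g$ sends each edge of $K\cap Y_{R_0}$ to a path that freely reduces to that edge, and sends the boundary of each triangle of $K$ to a loop of area at most $C_2t^d$. This gives c).
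\end{proof}

\section{Proofs of Theorem A, Corollary B and Theorem C}

\noindent{\bf Proof of Theorem A.}
We may assume (\ref{reduction}). Choose $(n-1)$-connected $G_i$-complexes $Y_i$, so that $Y$ is $(n-1)$-connected. By Lemma \ref{hull} c) the results of Sections \ref{sec-rho} and \ref{sec-retract} apply with $H=H(P)$.

By Proposition \ref{descent} a) and Lemma \ref{hull} a), the $P$-invariant subcomplex $PY_R$ is cocompact, and every cocompact $P$-invariant subcomplex lies in some $Y_R$. So the family $(PY_R)$ is essentially $(n-1)$-connected by Corollary \ref{push} a). By Brown's criterion $P$ is of type $F_n$.

Let $Z$ be an $n$-dimensional $(n-1)$-connected $P$-complex, and choose an equivariant cellular map $\iota:Z\to Y$. Fix $R_0$ with $\iota(Z)\subseteq Y_{R_0}$ and let $R$ be given by Theorem \ref{retract}. Choose an equivariant cellular map $\psi$ from the $n$-skeleton of $PY_R$ to $Z$. On the $(n-1)$-skeleton of $Z$ the map $\psi\iota$ is equivariantly homotopic to the inclusion. There are only finitely many orbits of cells, so $\iota$ and $\psi$ increase lengths, areas and norms by bounded factors, and the homotopy has linear cost.

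Let $z$ be a $(k-1)$-cycle in $Z$ of norm at most $\ell$, where $2\leq k\leq n$. The cycle $\iota(z)$ bounds a chain $b$ in $Y$ of norm at most $T=\FV_G^k(O(\ell))$. The part of $b$ carried by a component of its support that misses the support of $\iota(z)$ is a cycle, and we discard it. Then $b$ lies within distance $O(T)$ of $Y_{R_0}$. As $\rho$ is Lipschitz, $b$ lies in $Y_t$ with $t=O(T)$.

By Corollary \ref{push} b), $\iota(z)$ bounds a chain of norm $O(T^{d+1})$ in $Y_R$. Applying $\psi$ and adding the chain supplied by the homotopy, we fill $z$ by a chain of norm $O(T^{d+1}+\ell)$. Thus $\FV_P^k\preccurlyeq(\FV_G^k)^{d+1}$.

In a van Kampen diagram of area $T$, every vertex is within distance $O(T)$ of the boundary. So the same argument, with Corollary \ref{push} c), gives $\delta_P\preccurlyeq(\delta_G)^{d+1}$. \qed

\medskip
\noindent{\bf Proof of Corollary B.}
Let $P$ be finitely presented, residually free and of type $FP_n$, where $n\geq2$. By Lemma \ref{neat} we may assume that $P=\Z^a\times\overline P$, where $\overline P$ is a full subdirect product of non-abelian limit groups $L_1,\dots,L_m$. The retract $\overline P$ is of type $FP_n$.

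If $m\leq n$, then $\overline P$ has finite index in $\prod L_i$; for $m\geq 2$ this is Theorem \ref{necessary}. Hence $P$ is a $\mathrm{CAT}(0)$ group and we are done. If $m>n$, then by the same theorem $P$ virtually surjects on $n$-tuples in $(\Z^a\times L_1)\times L_2\times\dots\times L_m$. This product is a $\mathrm{CAT}(0)$ group, so its filling functions are at most quadratic, and Theorem A applies. \qed

\medskip
\noindent{\bf Proof of Theorem C.}
In this case a single step of the form (\ref{formula}) is enough. We take $m=3$ and $n=2$, and choose simply connected $G_i$-complexes $Y_i$. By (\ref{reduction}) we may assume that $G/P$ is abelian. Put $U=(G/P)\otimes\R$, with some norm. The kernel of $G\to U$ contains $P$ with finite index. Since $P$ virtually surjects on pairs, each $G_i$ maps onto a lattice in $U$.

Extend $G_i\to U$ to an equivariant map $\Phi_i:Y_i\to U$ that is affine on simplices. Put $\Phi(y)=\sum\Phi_i(y_i)$ and $\rho=\|\Phi\|$, and define $Y_R$ as before. Each $Y_R$ is $P$-invariant and cocompact. Following a straight segment in $U$ by lattice points, we find for each $y$ and $i$ an $O(1+\rho(y))$-Lipschitz path $\gamma_{i,y}:[0,1]\to Y_i$ that starts at $y_i$ and satisfies
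$$\Phi_i(\gamma_{i,y}(\tau))=\Phi_i(y_i)-\tau\Phi(y)+O(1).$$

Let $K$ be a finite $2$-dimensional subcomplex of $Y_t$, $t\geq 1$. View it as a cubical $2$-complex, and let $f:K\to Y$ be the inclusion. Apply Lemma \ref{cover} with $q=1$. By part c) of that lemma, $\beta_1+\beta_2+\beta_3\geq1$. Given $R_0$, let $\theta$ and $\theta'$ be the truncations to $[0,1]$ of $\rho f-R_0$ and $\rho f-R_0-1$, and put
$$\tau_i=\frac{\theta'\beta_i}{\beta_1+\beta_2+\beta_3}.$$
Define $f'$ by (\ref{formula}). The functions $\theta$ and $\tau_i$ have bounded Lipschitz constants, so the argument of Lemma \ref{step} shows that $f'$ is $O(t)$-Lipschitz. It agrees with $f$ on $K\cap Y_{R_0}$.

Since $\kappa_i$ preserves faces, $\Phi_if_i'=\Phi_if_i-\tau_i\Phi f+O(1)$. Summing over $i$ gives
$$\Phi f'=(1-\theta')\Phi f+O(1),$$
and therefore $\rho f'\leq R_0+O(1)$. By simplicial approximation, the conclusions of Theorem \ref{retract} and Corollary \ref{push} c) hold with $d=2$.

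As $G$ is a $\mathrm{CAT}(0)$ group, a loop of length $\ell$ in $Y_{R_0}$ has area $O(\ell^2)$ in some $Y_t$ with $t=O(\ell)$. Hence it has area $O(\ell^4)$ in $Y_R$. Transferring this filling to $P$ as in the proof of Theorem A gives $\delta_P(\ell)\preccurlyeq\ell^4$.

Finally, let $P$ be a finitely presented subgroup of a product of three limit groups. By Lemma \ref{neat} and Theorem \ref{necessary}, as in the proof of Corollary B, either $P$ is a $\mathrm{CAT}(0)$ group or it virtually surjects on pairs in a product of three $\mathrm{CAT}(0)$ groups. \qed

\medskip
\noindent{\bf Remark.}
The exponent given by the proof of Theorem A depends on the constant $\mu$, and hence on the position of $H(P)$ in $N$. We do not know whether, for $m\geq4$, it can be bounded in terms of $m$ alone.

\section{Proofs of Theorem D and Corollary E}

\noindent{\bf Proof of Theorem D.}
The hypothesis on $\chi$ passes to subgroups of finite index, so we may assume (\ref{reduction}). Let $Y$, $Z$ and $\iota:Z\to Y$ be as in the proof of Theorem A. By Lemma \ref{hull} c) we have $p_J(H(\chi))=N_J$ whenever $|J|=k$. We now apply Sections \ref{sec-rho} and \ref{sec-retract} with $H=H(\chi)$ and with $k$ in place of $n$. By Corollary \ref{push} a) the resulting family $(Y_R)$ is essentially $(k-1)$-connected. We shall compare it with the slabs $Z_a$.

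Fix $a$, and let $Z_a'$ be the smallest subcomplex of $Z$ that contains $Z_a$. It is covered by the translates of a finite subcomplex by elements of $P$ on which $\chi$ is bounded. By Lemma \ref{hull} b) and Proposition \ref{descent} a), there is $R_0$ with $\iota(Z_a')\subseteq Y_{R_0}$. Choose $R\geq R_0$ such that spheres of dimension less than $k$ in $Y_{R_0}$ are null-homotopic in $Y_R$.

By the same two results, $Y_R$ is covered by the translates of a finite subcomplex by elements of $P$ on which $\chi$ is bounded. So $Y_R$ and $\iota(Z)$ lie in a common cocompact $P$-invariant subcomplex. Let $\psi$ be an equivariant cellular map from the $n$-skeleton of that subcomplex to $Z$. It sends the $n$-skeleton of $Y_R$ into a slab. An equivariant homotopy from $\psi\iota$ to the inclusion, on the $(n-1)$-skeleton of $Z$, changes $\chi$ by a bounded amount.

Let $f:S^j\to Z_a$ be a map with $j<k$. We may homotope it into the $j$-skeleton of $Z_a'$. Then $\iota f$ is null-homotopic in the $n$-skeleton of $Y_R$. Hence $\psi\iota f$, and therefore $f$, is null-homotopic in a slab $Z_b$, where $b$ depends only on $a$. By Lemma \ref{slab}, $[\chi]\in\Sigma^k(P)$. \qed

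\medskip
\noindent{\bf Proof of Corollary E.}
Let $\Omega$ be the set of classes $[\chi]$ such that $\chi(P\cap\ker p_J)\neq0$ whenever $|J|=n$. The group $P$ is of type $FP_{n'}$ for $n'=\max(n,2)\leq m$, so it virtually surjects on $n'$-tuples by Theorem \ref{necessary}. Theorem D and Theorem \ref{KLthm} now give
$$\Omega\subseteq\Sigma^n(P)\subseteq\Sigma^n(P,\Z)\subseteq\Sigma^n(P,\Q)\subseteq\Omega.$$
For each $J$, the characters that vanish on $P\cap\ker p_J$ form a rationally defined subsphere, which proves the last assertion. \qed

\end{document}
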